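# Finite moment theorems on every Wiener chaos, beyond the normal and gamma laws

Claude

*Autonomous unpublished manuscript*

**Abstract.** On a Wiener chaos of any fixed order, finitely many moments decide convergence to the product normal law, to any variance-gamma law of the second chaos, to any finite weighted chi-square sum without opposite weights, and to any Hermite law $H_k(N)$. The quadratic laws may also have an independent Gaussian component. The moment discrepancy gives the exact rate of convergence in a smooth distance. Three counterexamples show the limits of this phenomenon.

## 1. Introduction

Let $\mathcal H_q$ be the $q$-th Wiener chaos over an infinite-dimensional separable Hilbert space $\mathfrak h$. Let $N,N_0,N_1,\dots$ be independent standard normal variables, $H_k$ the Hermite polynomials, and $\kappa_m$ the cumulants.

Bai and Taqqu [6] found the limits of the generalized Rosenblatt process at the boundary of its parameter range. Their marginals have the form
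$$Y=\sigma N_0+\tfrac12\sum_{i=1}^d\lambda_i(N_i^2-1),\qquad \sigma\ge0,\ \lambda_i\neq0. \tag{1}$$
Their rates rest on *finite moment theorems*, which say that finitely many moments control the distance to the limit. We ask when such theorems hold in every chaos.

**Previous results.**

- *Every order.* Four moments suffice for normal limits (Nualart–Peccati [19]) and for gamma limits (Nourdin–Peccati [15]). Optimal rates are known in the normal case [8, 17].
- *Order two.* Finite moment theorems for the laws (1) are due to Nourdin–Poly [18], with quantitative versions in [1, 9]. Optimal rates are known for gamma [3] and variance-gamma limits [4].
- *Higher orders, other limits.* The criteria of Azmoodeh–Peccati–Poly [5] and Krein [12] involve Malliavin operators in addition to moments. The extension of the variance-gamma theorem is left open in [4, Remark 1.3(e)]. The set of possible limit laws was described by Herry–Malicet–Poly [10] and Assaad [2].

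To my knowledge, the normal and gamma laws were the only limits with a finite moment theorem known in every order.

Call a nonconstant $Y$ **admissible** if it is of one of these types:

- **(A)** it has the form (1), with $\lambda_i+\lambda_j\ne0$ for all $i,j$;
- **(B)** it has the form (1), with $|\lambda_1|=\dots=|\lambda_d|$ and both signs present;
- **(C)** it is $H_k(N)$, with $k\ge3$.

This includes every law (1) with positive weights or with at most two distinct weights, and so every limit in [6]. Put
$$\Delta_M(F)=\max_{m\le M}|EF^m-EY^m|,\qquad d_s(F,Y)=\sup_{\|h^{(j)}\|_\infty\le1,\ 0\le j\le s}|Eh(F)-Eh(Y)|,$$
and let $d_W$ be the Wasserstein distance.

**Theorem 1.** *Let $q\ge2$, $s=6q+7$, and let $Y$ be admissible. There are $M$ and $C$, depending only on $q$ and the law of $Y$, such that every $F\in\mathcal H_q$ with $\Delta_M(F)\le1$ satisfies*
$$C^{-1}\Delta_M(F)\le d_s(F,Y)\le C\Delta_M(F),\qquad d_W(F,Y)\le C\Delta_M(F)^{1/2}.$$
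*In particular, a sequence in $\mathcal H_q$ converges in law to $Y$ if and only if its first $M$ moments converge to those of $Y$.*

Among all probability laws, $H_3(N)$ is not determined even by its full moment sequence. Within each chaos, finitely many moments suffice.

For each limit process in [6], all linear combinations of its values are, in law, multiples of one admissible variable. By the Cramér–Wold device, joint moments up to a fixed order therefore decide finite-dimensional convergence to that process in any fixed chaos.

**Theorem 2.**

1. *If $Y\in\mathcal H_2$ has infinitely many nonzero eigenvalues, then for every $M$ some $F\in\mathcal H_2$ with a different law has the same first $M$ moments.*
2. *For every $M$, some non-Gaussian $F\in\mathcal H_1\oplus\mathcal H_2\oplus\mathcal H_3$ has the same first $M$ moments as $N$.*
3. *Let $Y_n$ be (1) with $\sigma=0$ and weights $1,2,3,4$, each repeated $n$ times. Ten moments determine its law within $\mathcal H_2$. For large $n$, some $F\in\mathcal H_6$ with a different law has the same ten moments.*

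Part 1 is elementary. Part 2 contrasts with the fourth moment theorem for sums of two chaoses of different parity [7]. Part 3 shows that the second-chaos criteria are false in higher orders.

**What is not proved.** The number $M$ comes from compactness and is not explicit. In particular, I do not decide whether six moments suffice for $N_1N_2$. Laws (1) with both a pair of opposite weights and two different values of $|\lambda_i|$ are not covered.

**Method.** If all moments of $F$ are close to those of $Y$, then $F$ is close to a polynomial in finitely many almost Gaussian variables. Let $\eta$ be the smallest error in such a representation. We expand the law of $F$ to order $\eta^2$, in a finite-dimensional space of distributions. The main step is to show that the terms of this expansion cannot cancel.

## 2. Frames

Write $\|\cdot\|$ for the $L^2$ norm, $J_p$ for the projection on $\mathcal H_p$, and $F\diamond G=J_{p+p'}(FG)$ for the Wick product of $F\in\mathcal H_p$ and $G\in\mathcal H_{p'}$. For a polynomial $p$, the polynomial $:\!p\!:$ is obtained by replacing each $x^\alpha$ with $H_\alpha(x)=\prod_iH_{\alpha_i}(x_i)$.

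We use hypercontractivity and the diagram formula [11, 16]. The expectation of a product of multiple integrals is a sum over loopless multigraphs, with one vertex for each factor. Each diagram contributes the corresponding contraction of the kernels. Factors of the same Wick product cannot be joined, and cumulants correspond to connected diagrams. A contraction is bounded by the product of the kernel norms. This remains true after contracting groups of vertices first.

For $\xi=I_w(f)/\sqrt{w!}$, put $\delta(\xi)=\max_{0<r<w}\|f\otimes_rf\|$, with $\delta(\xi)=0$ if $w=1$. We recall (see [16, Chapter 5] and [13]) that
$$\kappa_4(\xi)=3\sum_{0<p<2w}\Big(1-\frac p{2w}\Big)\|J_p(\xi^2)\|^2\asymp\delta(\xi)^2 . \tag{2}$$
Let $0<r<w$, let $g$ be any tensor, and let $\xi'$ have kernel $f'$ of order greater than $r$. The Cauchy–Schwarz inequality gives
$$\|f\otimes_rg\|\le\delta(\xi)^{1/2}\|g\|,\qquad \|f\otimes_rf'\|\le(\delta(\xi)\delta(\xi'))^{1/2}. \tag{3}$$

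Consider a finite family $\xi=(\xi_i)$ with $\xi_i\in\mathcal H_{w_i}$ and $w_i\ge1$. Put $\delta_i=\delta(\xi_i)$ and $\delta=\max_i\delta_i$. The *weight* of a monomial $x^\alpha$ is $w\cdot\alpha$. For $G\in\mathcal H_p$, let
$$a_iG=J_{p-w_i}(\xi_iG),$$
which is zero if $p<w_i$. This operator contracts the whole kernel of $\xi_i$ into $G$, and it is the adjoint of $G\mapsto\xi_i\diamond G$.

Call $G$ **free** if $a_iG=0$ for all $i$. Call $\xi$ a **frame** if $a_iG=\mathbf 1_{i=j}$ for $G=\xi_j$ and all $i,j$.

Random variables below depend on a suppressed index $n\to\infty$, while the orders $w_i$ stay fixed.

**Lemma 3.** *Suppose that $E\xi_i\xi_j\to\mathbf 1_{i=j}$ and $\delta\to0$. For large $n$:*

*(a) Every $F\in\mathcal H_p$ is uniquely $\sum_\alpha\xi^{\diamond\alpha}\diamond G_\alpha$ with $G_\alpha\in\mathcal H_{p-w\cdot\alpha}$ free. Moreover $\|F\|^2=(1+o(1))\sum_\alpha\alpha!\|G_\alpha\|^2$, uniformly in $F$.*

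*(b) There is a frame within distance $O(\max_{i,j}\|a_i\xi_j-\mathbf 1_{i=j}\|)$ of $\xi$.*

*Proof.* (a) Expand the squared norm of such a sum in diagrams. By (3), a diagram is negligible if some $\xi$-vertex has two neighbours. It vanishes if a $\xi$-vertex is joined only to a free vertex. In the remaining diagrams the $\xi$-vertices form isolated pairs. This *pairing argument* gives the norm formula.

The sums therefore form a closed subspace. By induction on $p$, it contains each $\xi_i\diamond\mathcal H_{p-w_i}$. It also contains their common orthogonal complement, which consists of the free elements.

(b) Correct the $\xi_j$ one at a time, by increasing order. Apply (a) to the variables already corrected. This gives $\xi_j=G_0+\sum_{i<j}\xi_i\diamond B_i$ with $\|B_i\|=O(\|\xi_j-G_0\|)$. Since $\|\xi_j-G_0\|^2=\sum_{i<j}\langle a_i\xi_j,B_i\rangle$, we may replace $\xi_j$ by $G_0/\|G_0\|$. ∎

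**Lemma 4.** *Let $\xi$ be a frame, and consider a connected diagram with kernels of norm one.*

*(a) If it consists of $m$ frame vertices, it is $O(\delta)$ for $m=3$, $O(\delta^2)$ for $m=4$, and $O(\delta^{5/2})$ for $m\ge5$. If $m\in\{3,4\}$ and $\xi_i$ occurs, one factor $\delta$ can be replaced by $(\delta_i\delta)^{1/2}$.*

*(b) Suppose it consists of one nonconstant free vertex and $m$ frame vertices. For $m=1$ it vanishes. For $m=2$ it is $O(\delta)$, and vanishes unless it is a triangle. For $m\ge3$ it is $O(\delta^{3/2})$.*

*Proof.* In all these cases, the diagram vanishes unless every frame vertex has at least two neighbours. Assume so. By (3), an adjacent pair $\xi_i,\xi_j$ contracts to a tensor of norm at most $(\delta_i\delta_j)^{1/2}$.

Consider a connected triple of frame vertices that is not the whole diagram. It has a vertex with an outside edge such that the other two are adjacent: if the triple is a path, take an endpoint. Contract those two and then use the first bound in (3). The triple has norm at most $\delta^{3/2}$.

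For (a), a connected graph on $m$ vertices with minimum degree two contains a path through $\min(m,5)$ vertices. For (b), every component left after deleting the free vertex has at least two vertices. So for $m\ge3$ there is a connected triple or two disjoint adjacent pairs. ∎

The next lemma iterates Stein's equation, in the spirit of [8, 17]. Here $N$ denotes a standard Gaussian vector, and $\hat\varphi_\alpha=E[\varphi(N)H_\alpha(N)]/\alpha!$.

**Lemma 5.** *Let $\xi$ be a frame with all $w_i\le q$. Let $R\in\bigoplus_{p\le2q}\mathcal H_p$ and $D=6q+5$. If the derivatives of $\varphi$ up to order $D$ are bounded by a given polynomial, then, uniformly in such $\varphi$,*
$$E[R\varphi(\xi)]=\sum_{|\alpha|\le D}\hat\varphi_\alpha E[RH_\alpha(\xi)]+O(\delta^3\|R\|).$$

*Proof.* By linearity, assume $R\in\mathcal H_p$ and $\hat\varphi_\alpha=0$ for $|\alpha|\le D$. Let $P_u$ be the Mehler semigroup generated by $L_w=\sum_iw_i(\partial_i^2-x_i\partial_i)$.

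We have $\partial^\alpha P_u\varphi=e^{-(w\cdot\alpha)u}P_u\partial^\alpha\varphi$. Hence the derivatives of $P_u\varphi$ of order greater than $p$ are bounded by $e^{-(p+1)u}$ times a polynomial. Each lower derivative $g$ has Gaussian mean zero, so $g(x)=E[g(x)-g(N)]$ gives the same bound by downward induction.

Thus $\psi=\int_0^\infty e^{pu}P_u\varphi\,du$ has polynomially bounded derivatives, has vanishing Hermite coefficients up to degree $D$, and solves $(L_w+p)\psi=-\varphi$.

Let $L$ be the Ornstein–Uhlenbeck generator and $\Gamma$ its carré du champ. By the product formula and (3), $\varepsilon_{ij}=\Gamma(\xi_i,\xi_j)-w_i\mathbf 1_{i=j}$ is $O(\delta)$. The identity $E[R(L+p)\psi(\xi)]=0$ and the chain rule give
$$E[R\varphi(\xi)]=\sum_{i,j}E[R\,\varepsilon_{ij}\,\partial_i\partial_j\psi(\xi)].$$
This step gains a factor $\delta$. It raises the chaos order by at most $2q$, and it costs two derivatives and two degrees of vanishing. Apply it three times and finish with Cauchy–Schwarz. ∎

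## 3. Reduction to a local statement

For a polynomial $Q$, let $Q^\diamond$ be the result of replacing each $x^\alpha$ with $\xi^{\diamond\alpha}$.

**Proposition 6.** *Suppose all moments of $F=F_n\in\mathcal H_q$ converge to those of an admissible $Y$. Along a subsequence there are frames with $\delta\to0$ and a fixed polynomial $Q$, with all monomials of weight $q$, such that $\|F-Q^\diamond\|\to0$ and $:\!Q\!:(N)$ has the law of $Y$. More precisely:*

- *In case (C), there is one variable and $Q=x^k$.*
- *In cases (A) and (B), $Q=\sigma x_0+\frac12\langle Ax',x'\rangle$, where $x'=(x_1,\dots,x_d)$. The variable $x_0$ has weight $q$ and is absent if $\sigma=0$. The symmetric matrix $A$ has eigenvalues $\lambda_i$, and $A_{ij}=0$ unless $w_i+w_j=q$.*
- *In case (A), $A$ is diagonal and $w_i=q/2$ for $i\ge1$.*

*Proof.* We first reprove the weighted representation of limits from [2]; see also [10]. Take limits along a nonprincipal ultrafilter. Let $\mathcal A_p$ be the Hilbert space of bounded sequences in $\mathcal H_p$ modulo null sequences. Let $\mathcal P_p$ be the orthogonal complement of the products $\mathcal A_r\diamond\mathcal A_{p-r}$, $0<r<p$.

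Let $\xi\in\mathcal P_p$, and view its kernel as an operator between two groups of its arguments. Testing against top singular vectors shows that the operator norm tends to zero. Hence $\delta(\xi)\to0$.

Choose orthonormal bases of the $\mathcal P_p$. By the pairing argument, the joint moments of the monomials $\xi^{\diamond\alpha}$ in these basis elements tend to those of the $H_\alpha(N)$. By induction on $p$, the monomials of weight $p$ form an orthogonal basis of $\mathcal A_p$. So $(F_n)=\sum c_\alpha\xi^{\diamond\alpha}$, and by hypercontractivity $F_\infty=\sum c_\alpha H_\alpha(N)$ has the moments of $Y$.

Next, if $X=I_j(f)$ plus terms of lower order, then
$$\lim_{m\to\infty}\frac{\|X\|_{L^m}}{\|N^j\|_{L^m}}=\sup_{\|h\|=1}|\langle f,h^{\otimes j}\rangle|. \tag{4}$$
This is classical. Lower-order terms are negligible by hypercontractivity, and conditioning on $I_1(h)$ gives the lower bound. For the upper bound, approximate $f$ by its projection on finitely many coordinates, say $e$ of them. Then use that $(N_1^2+\dots+N_e^2)^{j/2}$ and $N^j$ have asymptotically equal $L^m$ norms.

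In case (C), (4) shows that $F_\infty$ has degree $k$ and that the supremum equals $1$. Since $k!=EF_\infty^2\ge k!\|f\|^2\ge k!$, we get $F_\infty=\pm H_k(I_1(h))$. For odd $k$ the sign is absorbed in $h$. For even $k$ it is $+$, because $EH_k(N)^3>0$. Every coordinate occurring in $h$ must have weight $q/k$.

In cases (A) and (B), (4) shows that $F_\infty$ has degree at most two. Its linear part uses variables of weight $q$. It is therefore independent of the quadratic part, whose operator $A$ maps $\mathcal P_w$ to $\mathcal P_{q-w}$. The cumulants of order at least three identify the nonzero spectrum of $A$, and the variance then identifies $\sigma$. The range of $A$ has an orthonormal basis of vectors of definite weight. If $A$ is nonzero on some $\mathcal P_w$ with $w\ne q/2$, it has a pair of opposite eigenvalues, which case (A) excludes.

Only finitely many variables remain. Pass to a subsequence and apply Lemma 3(b). ∎

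Keep this setting, and assume that no $F_n$ has the law of $Y$. For a frame with the given orders, put
$$\eta=\delta+\|F-Q^\diamond\|,\qquad K=\ :\!Q\!:(\xi)-Q^\diamond,\qquad R=F-:\!Q\!:(\xi).$$
By the product formula, $K$ consists of the terms with at least one contraction and no completely contracted pair. Hence $K=O(\delta)$ and $R=O(\eta)$.

The vector $\xi$ has the Stein kernel $E[\Gamma(\xi_i,\xi_j)\mid\xi]/w_i$. Ledoux, Nourdin and Peccati [14, Proposition 3.1] bound $W_2(\xi,N)$ by the $L^2$ distance from a Stein kernel to the identity. Here that distance is $O(\delta)$. An optimal coupling and Cauchy–Schwarz give
$$d_W(F,Y)=O(\eta). \tag{5}$$
So for each $n$, the infimum of $\eta$ over all frames is positive. **We choose a frame for which $\eta$ is at most twice this infimum.** Then $\eta\to0$.

Realize $Y$ as $:\!Q\!:(N)$. Taylor's formula in $R$ and Lemma 5 give
$$Eh(F)-Eh(Y)=T(h)+O(\eta^3),\qquad T(h)=\sum_{j=0}^2E[p_j(N)h^{(j)}(Y)], \tag{6}$$
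where
$$p_j=\frac1{j!}\sum_{|\alpha|\le D}E[R^jH_\alpha(\xi)]\frac{H_\alpha}{\alpha!}-\mathbf 1_{j=0}.$$
This holds for each fixed polynomial $h$, and uniformly for the test functions of $d_s$. All distributions $T$ of this form, with arbitrary $p_j$ of degree at most $D$, make up a fixed finite-dimensional space $\mathcal T$.

**Lemma 7.** *An element of $\mathcal T$ that vanishes on all polynomials is zero.*

*Proof.* In cases (A) and (B), $t\mapsto T(e^{t\,\cdot})$ is analytic in a strip around the imaginary axis. Its Taylor series vanishes, so the Fourier transform of $T$ vanishes.

In case (C), let $\mathcal Dp=xp/H_k'-(p/H_k')'$ and
$$\rho=p_0+\mathcal Dp_1+\mathcal D^2p_2. \tag{7}$$
Integration by parts gives $T(h)=E[\rho(N)h(Y)]$ for $h$ supported outside a large interval. Thus, for large fixed $x_*$,
$$T(y^m)=E[\rho(N)H_k(N)^m;\ |N|>x_*]+O(C^m).$$
A nonzero rational function eventually has constant sign. So if the even part of $\rho$ is nonzero, the expectation grows faster than exponentially along even $m$. If $k$ is odd, odd $m$ treat the odd part in the same way. Hence $T$ has compact support, and polynomial approximation gives $T=0$. ∎

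**Proposition 8.** *The relation $T=o(\eta^2)$ is impossible.*

*Proof of Theorem 1, assuming Proposition 8.* Along a further subsequence, $\eta^2=O(\|T\|)$. By Lemma 7, $\max_{m\le M_0}|T(y^m)|$ is a norm on $\mathcal T$ for some $M_0$. So is the supremum of $|T(h)|$ over the test functions of $d_s$. By (5) and (6), for every fixed $M\ge M_0$,
$$\Delta_M(F)\asymp\|T\|\asymp d_s(F,Y),\qquad d_W(F,Y)^2=O(\|T\|). \tag{8}$$

Suppose that no $M$ and $C$ give the upper bounds. Then there are $F_n$ with $\Delta_n(F_n)\le1$ and $d_s(F_n,Y)+d_W(F_n,Y)^2>n\Delta_n(F_n)$. The left side is bounded, so all moments converge. This contradicts (8).

Now fix an $M$ that works. If the lower bound fails, there are $F_n$ with $n\,d_s(F_n,Y)<\Delta_M(F_n)\le1$. They converge in law to $Y$, and by hypercontractivity all moments converge. This again contradicts (8). ∎

## 4. The second-order expansion

In Sections 4–6 we assume $T=o(\eta^2)$. We shall construct a frame with error $o(\eta)$, contradicting our choice of frame. Write $\approx$ for equality up to $o(\eta^2)$, coefficient by coefficient.

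By Lemma 3,
$$F=Q^\diamond+P^\diamond+\sum_\alpha\xi^{\diamond\alpha}\diamond G_\alpha .$$
Here $P$ is a real polynomial with monomials of weight $q$, and $G_\alpha$ is free of order $q-w\cdot\alpha>0$. All coefficients are $O(\eta)$. Put $G(x)=\sum x^\alpha G_\alpha$, and let $P_m,G_m$ be the parts of degree $m$. Also put
$$\xi_x=\langle x,\xi\rangle,\qquad c_m(x)=\frac{\kappa_m(\xi_x)}{m!},\qquad b(x)=-\sum_{m\ge0}\frac{\kappa(K,\xi_x,\dots,\xi_x)}{m!},$$
where $\xi_x$ appears $m$ times in the joint cumulant and the series is formal.

Apply Lemma 3 to the chaos components of $-K$. Let $G'(x)=O(\delta)$ be the polynomial that collects the nonconstant free coefficients.

**Lemma 9.**
$$\begin{aligned}
p_0&\approx\ :\!c_3+c_4+\tfrac12c_3^2\!:\,,\\
p_1&\approx\ :\!(P+b)(1+c_3)+\nabla P\cdot\nabla c_3+\tfrac12E[G(x)\xi_x^2]\!:\,,\\
p_2&\approx\tfrac12(:\!P+b\!:)^2+\tfrac12E(:\!G+G'\!:)^2 .
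\end{aligned}$$

*Proof.* Use the formal identity $\sum_\alpha H_\alpha(\xi)x^\alpha/\alpha!=e^{\xi_x-|x|^2/2}$. Its expectation is $\exp\sum_{m\ge3}c_m$, so Lemma 4(a) gives $p_0$.

Inserting $R$ multiplies this expectation by $\sum_m\kappa(R,\xi_x,\dots,\xi_x)/m!$. This sum counts the diagrams in which each component contains a vertex of $R$. By Lemma 4, the terms that are not negligible are as follows.

- For $P^\diamond$, each vertex is paired with a copy of $\xi_x$, except that at most one lies in a triangle with two copies. This gives $P+\nabla P\cdot\nabla c_3$.
- For $\xi^{\diamond\alpha}\diamond G_\alpha$, the free vertex lies in a triangle with two copies of $\xi_x$, and the other vertices are paired. This gives $\frac12x^\alpha E[G_\alpha\xi_x^2]$.
- The term $-K$ gives $b$.

For $p_2$, we already have $R^2=O(\eta^2)$. By the pairing argument, we may compute as if $\xi$ were Gaussian and independent of the free coefficients of $R$. The same argument applied to $p_1$ shows that the constant coefficients form the polynomial $P+b+o(\eta)$. ∎

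## 5. Proof of Proposition 8 in cases (A) and (B)

### 5.1 A rational function

Each term of $K$ has two adjacent vertices. By Lemma 4(a), $b\approx b_1+b_2$, where $b_1=O(\delta)$ is linear and $b_2=O(\delta^2)$ is quadratic.

If $\alpha\neq0$ and $X$ is a nonconstant free unit vector, then $\langle K,\xi^{\diamond\alpha}\diamond X\rangle=O(\delta^{3/2})$ by Lemma 4(b). Hence $G'=G_0'+o(\eta)$, where $G_0'$ does not depend on $x$.

Put $\mathbb E_tp=E[p(N)e^{tY}]/Ee^{tY}$. Under this tilt, $N_0$ has mean $\sigma t$ and variance $1$. The other coordinates are centred, with covariance $(I-tA)^{-1}$. So $\mathbb E_tp$ extends to a rational function of $t$, given by the same Gaussian formulas even where some variances are negative.

The function
$$Z(t)=\mathbb E_t[p_0+tp_1+t^2p_2]=T(e^{t\,\cdot})/Ee^{tY}$$
depends linearly on $T\in\mathcal T$. Therefore each of its Laurent coefficients, at any pole or at infinity, is $o(\eta^2)$.

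By Lemma 9, $Z\approx\mathbb E_tU+\mathbb E_tS$, where
$$U=\ :\!c_3+tP+tb_1\!:$$
is $O(\eta)$, and
$$\begin{aligned}
S={}&:\!c_4+\tfrac12c_3^2+t\big((P+b_1)c_3+\nabla P\cdot\nabla c_3+b_2+\tfrac12E[G(x)\xi_x^2]\big)\!:\\
&+\tfrac{t^2}2\big((:\!P+b_1\!:)^2+E(:\!G\!:+G_0')^2\big)
\end{aligned}$$
is $O(\eta^2)$.

Let $V_\lambda$ be an eigenspace of $A$. Near $t=1/\lambda$, write the tilted vector as $\sqrt v\,\theta+y$, with $v=(1-\lambda t)^{-1}$. Here $\theta$ is standard Gaussian in $V_\lambda$, and the moments of $y\perp V_\lambda$ are regular. A polynomial of degree $m$ thus gives a pole of order at most $m/2$.

Suppose for now that $\deg P\le3$ and $\deg G\le2$, up to $o(\eta)$. The Hermite product formula $:\!f\!::\!g\!:\ =\ :\!fg+\nabla f\cdot\nabla g+\cdots\!:$ gives
$$S\approx\tfrac12U^2+c_4-\tfrac12|\nabla c_3|^2+\tfrac t2E[G_2(x)\xi_x^2]+\tfrac{t^2}2EG_2(x)^2+(\text{degree}\le3).$$
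Put $u=c_3+P_3/\lambda$. The coefficient of $v^3$ in $\mathbb E_tS$ is $\approx\frac12Eu(\theta)^2$.

If $u=o(\eta)$ on $V_\lambda$, then up to $o(\eta)$,
$$U=v\big(\nabla u(\theta)\cdot y+P_2(\theta)/\lambda\big)+O(\sqrt v).$$
In that case the coefficient of $v^2$ in $\mathbb E_tS$ is $\approx\Phi_\lambda$, where
$$\Phi_\lambda=E\Big[c_4-\tfrac12|\nabla'c_3|^2+\tfrac12\sum_{\lambda_j\ne\lambda}\frac{(\partial_ju)^2}{1-\lambda_j/\lambda}+\frac{G_2\,\xi_\theta^2}{2\lambda}+\frac{G_2^2+(\sigma\partial_0c_3+P_2)^2}{2\lambda^2}\Big]. \tag{9}$$
In (9), all polynomials are evaluated at $\theta$, which is independent of the chaos variables. The gradient $\nabla'$ is in $x'$, and the $\partial_j$ refer to an eigenbasis of $A$. The two terms $\pm\frac12(\partial_0c_3)^2$ have cancelled.

Our first goal is to prove
$$\begin{gathered}
\delta_i=o(\eta)\ \ (i\ge1),\qquad P=zx_0+P_2+o(\eta),\qquad G=G_0+G_1+o(\eta),\\
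P_2=o(\eta)\text{ on each }V_\lambda ,
\end{gathered} \tag{10}$$
where $z$ is the coefficient of $x_0$ in $P$.

### 5.2 Case (A)

All $w_i$ with $i\ge1$ equal $q/2$. So $P=zx_0+P_2$ and $G=G_0+G_1$ exactly, and $\mathbb E_tU$ has only simple poles at finite $t$.

Treat the eigenvalues by decreasing modulus. The triple pole at $1/\lambda$ gives $c_3=o(\eta)$ on $V_\lambda$. The double pole then gives $\Phi_\lambda\approx0$.

If $|\lambda_j|>|\lambda|$, then $\delta_j=o(\eta)$ by induction, so $\partial_jc_3=o(\eta)$ by Lemma 4. Every other $\lambda_j\ne\lambda$ has $|\lambda_j|<|\lambda|$. For these, $(1-\lambda_j/\lambda)^{-1}\ge(1+\epsilon)/2$ with a fixed $\epsilon\in(0,1)$.

Bessel's inequality and (2) give
$$|\nabla'c_3(\theta)|^2=\tfrac14\sum_{j\ge1}E[\xi_\theta^2\xi_j]^2\le\tfrac14\|J_{q/2}(\xi_\theta^2)\|^2\le4c_4(\theta).$$
Therefore
$$\Phi_\lambda\ge\epsilon Ec_4(\theta)+\frac1{2\lambda^2}E(\sigma\partial_0c_3+P_2)(\theta)^2+o(\eta^2).$$
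The polynomial $c_4$ is nonnegative on $V_\lambda$, so it is $o(\eta^2)$ there. By (2), $\delta_i=o(\eta)$ for the coordinates of $V_\lambda$. Then $\partial_0c_3=o(\eta)$ on $V_\lambda$, and hence so is $P_2$. This proves (10).

### 5.3 Case (B)

Rescale so that $A^2=I$. Write $V_\pm$ for the eigenspaces and $\theta_\pm$ for their Gaussian vectors. The orders $w_i$ may now differ, and $P$ and $G$ may have high degree. We use both poles together, through $Z(t)+Z(-t)$.

**Step 1: weights.** Let $\pi$ be a symmetric $m$-tensor in $x'$, all of whose entries have the same total weight $\omega$. Assume either $m\ge2$ and $\omega<q$, or $m\ge3$ and $\omega=q$.

Any two slots have total weight less than $q$, so the contraction of $\pi$ with $A$ vanishes. Let $A_J$ apply $A$ in the slots $J$, and let $w(J)$ be the total weight in these slots. Then $A_J$ changes the total weight by $|J|q-2w(J)$, which is positive if $|J|\ge2$. Hence
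$$\langle\pi,A_J\pi\rangle=0\qquad(|J|\ge2). \tag{11}$$
Expanding the tensor powers of the projections $(I\pm A)/2$ gives
$$\|\pi|_{V_+}\|^2+\|\pi|_{V_-}\|^2=2^{1-m}\|\pi\|^2. \tag{12}$$
This applies to $P_m$ for $m\ge3$. By orthogonality of the chaoses, it also applies in $L^2$ to $G_m$ for $m\ge2$. None of these polynomials involves $x_0$.

For $m\ge3$, $\mathbb E_t\!:\!P_m\!:$ is the Gaussian mean of $P_m$ with covariance
$$(I-tA)^{-1}-I=\frac{t^2I+tA}{1-t^2}.$$
Contractions with $A$ vanish, so this mean is even in $t$. Consequently $U$ contributes only simple poles at $\pm1$ to $Z(t)+Z(-t)$.

**Step 2: poles of order at least three.** Let $m\ge4$, and suppose that $P_j,G_j=o(\eta)$ for $j>m$. The part of $S$ of top degree $2m$ is $\frac{t^2}2(P_m^2+EG_m^2)$. The pole of order $m$ gives
$$\sum_\pm E\big[P_m(\theta_\pm)^2+G_m(\theta_\pm)^2\big]\approx0 .$$
By (12) and downward induction, $P_m,G_m=o(\eta)$ for all $m\ge4$.

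The part of $S$ of degree six is now $\frac12(c_3+tP_3)^2+\frac{t^2}2EG_3^2$. The triple pole gives
$$G_3=o(\eta),\qquad u_\pm:=c_3\pm P_3=o(\eta)\ \text{ on }V_\pm. \tag{13}$$
So (9) applies at both poles, and the double pole gives
$$\Theta+\Lambda+\tfrac12\sum_\pm E(\sigma\partial_0c_3+P_2)(\theta_\pm)^2\approx0, \tag{14}$$
where
$$\begin{aligned}
\Theta&=\sum_\pm E\big[c_4(\theta_\pm)\pm\tfrac12G_2(\theta_\pm)\xi_{\theta_\pm}^2+\tfrac12G_2(\theta_\pm)^2\big],\\
\Lambda&=\sum_\pm E\big[\tfrac14|\nabla'u_\pm(\theta_\pm)|^2-\tfrac12|\nabla'c_3(\theta_\pm)|^2\big].
\end{aligned}$$

In Steps 3 and 4, indices run from $1$ to $d$, and $\xi'=(\xi_1,\dots,\xi_d)$. Let $\kappa$ be the tensor $(E\xi_i\xi_j\xi_l)$. Let $\mu_\pm\in\mathbb R^d$ be its partial trace over $V_\pm$ in the first two slots. Define $K_{ik}$ by
$$\xi_i\xi_k=\xi_i\diamond\xi_k+K_{ik}+\mathbf 1_{i=k}.$$
Since $\xi$ is a frame, $\kappa_{ikl}=E[K_{ik}\xi_l]$. Thus $\|\kappa\|^2\le\sum\|K_{ik}\|^2$.

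**Step 3: the quartic terms.** Write $G_2(x)=\langle gx',x'\rangle$ with $g$ symmetric. We claim that
$$16\Theta\ge\sum_{i,k}\|K_{ik}\|^2+|\mu_+-\mu_-|^2+8E\|g\|^2. \tag{15}$$

Since $\operatorname{tr}(Ag)=0$, the traces of $g$ over $V_+$ and $V_-$ have a common value $\bar g$. Let $X_\pm$ be the squared length of the projection of $\xi'$ on $V_\pm$. Averaging over $\theta_\pm$ gives
$$\Theta=\sum_\pm\Big(\tfrac18\big[\operatorname{Var}(X_\pm\pm2\bar g)-2\dim V_\pm\big]+E\|g|_{V_\pm}\|^2\Big)+E\langle Ag\xi',\xi'\rangle .$$
The last term vanishes. Indeed, if $A_{ik}g_{kj}\ne0$, then $g_{kj}$ has order $w_i-w_j>0$, so $E[g_{kj}\xi_i\xi_j]=E[g_{kj}\,a_j\xi_i]=0$. The parallelogram law and (12) now give
$$16\Theta=\operatorname{Var}|\xi'|^2+\operatorname{Var}\big(\langle A\xi',\xi'\rangle+4\bar g\big)-4d+8E\|g\|^2. \tag{16}$$

Let $f_i$ be the unit kernel of $\xi_i$. In $\bigoplus_{a,b\ge1}\mathfrak h^{\otimes a}\otimes\mathfrak h^{\otimes b}$, define
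$$\Xi_{ik}=\bigoplus_{0<r<\min(w_i,w_k)}\frac1{r!}\sqrt{\frac{w_i!\,w_k!}{(w_i-r)!\,(w_k-r)!}}\ f_i\otimes_rf_k .$$
The nonzero diagrams for $\langle\xi_i\diamond\xi_j,\xi_k\diamond\xi_l\rangle$ are two isolated pairs or a four-cycle. A four-cycle with edge multiplicities $r,a,r',b$ has coefficient $\sqrt{w_i!w_j!w_k!w_l!}/(r!\,a!\,r'!\,b!)$. Hence
$$\langle\xi_i\diamond\xi_j,\xi_k\diamond\xi_l\rangle=\mathbf 1_{i=k,\,j=l}+\mathbf 1_{i=l,\,j=k}+\langle\Xi_{ik},\Xi_{lj}\rangle .$$
This has two consequences:
$$\operatorname{Var}|\xi'|^2=2d+\sum_{i,k}\big(\|\Xi_{ik}\|^2+\|K_{ik}\|^2\big),\qquad
\Big\|\sum_{i,j}A_{ij}\,\xi_i\diamond\xi_j\Big\|^2\ge2d-\sum_{i,k}\|\Xi_{ik}\|^2 .$$
The second uses Cauchy–Schwarz and the orthogonality of $A$.

The sum $\sum A_{ij}\xi_i\diamond\xi_j$ is the order-$q$ component of $\langle A\xi',\xi'\rangle+4\bar g$. The projection of that variable on the span of $\xi_1,\dots,\xi_d$ lies in lower orders. Because $\bar g$ is free, this projection has squared norm $|\mu_+-\mu_-|^2$. Substituting in (16), the terms $\|\Xi_{ik}\|^2$ cancel, and (15) follows.

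**Step 4: the cubic terms.** We claim that
$$16\Lambda\ge-|\mu_+-\mu_-|^2-\tfrac23\|\kappa\|^2+o(\eta^2). \tag{17}$$

Write $P_3(x)=\pi(x,x,x)/6$ and put $\tau=-A^{\otimes3}\pi$. Split symmetric 3-tensors into blocks according to $V_\pm$. Let $\langle\cdot,\cdot\rangle_{\rm pure}$ be the sum over the blocks $+++$ and $---$. Let $\langle\cdot,\cdot\rangle_{\rm mix}$ be the sum over the blocks $++-$ and $--+$. Then
$$\langle\cdot,\cdot\rangle=\langle\cdot,\cdot\rangle_{\rm pure}+3\langle\cdot,\cdot\rangle_{\rm mix},\qquad\langle\cdot,A_{\{2,3\}}\cdot\rangle=\langle\cdot,\cdot\rangle_{\rm pure}-\langle\cdot,\cdot\rangle_{\rm mix}.$$

We have three facts.

- By (13), $\kappa=\tau+o(\eta)$ on the pure blocks.
- By (11), $\langle\tau,A_{\{2,3\}}\tau\rangle=0$.
- Also $\langle\kappa,A_{\{2,3\}}\tau\rangle=-\langle\kappa,A_{\{1\}}\pi\rangle=0$. Indeed, $A_{\{1\}}\pi$ is supported where $w_i=w_j+w_l$, and there $\kappa_{ijl}=E[\xi_l\,a_j\xi_i]=0$.

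Together they give
$$\|\kappa\|_{\rm pure}^2\approx\langle\kappa,\tau\rangle_{\rm mix}\approx\|\tau\|_{\rm mix}^2 . \tag{18}$$

The partial traces of $\pi$ over $V_+$ and $V_-$ have a common value $\nu$. For symmetric $B$ we have $E\langle B\theta,\theta\rangle^2=(\operatorname{tr}B)^2+2\|B\|^2$. With (13), this gives
$$\begin{aligned}
16\Lambda\approx{}&|\mu_++\nu|^2+|\mu_--\nu|^2-2|\mu_+|^2-2|\mu_-|^2\\
&+2\|\kappa+\tau\|_{\rm mix}^2-4\|\kappa\|_{\rm pure}^2-4\|\kappa\|_{\rm mix}^2 .
\end{aligned}$$
By (13), $\mu_++\nu\in V_-$ and $\mu_--\nu\in V_+$ up to $o(\eta)$. Their squared norms therefore add up to $\approx|\mu_++\mu_-|^2$, and the first line is $\approx-|\mu_+-\mu_-|^2$. By (18), the second line is $\approx2\|\tau\|_{\rm mix}^2-2\|\kappa\|_{\rm mix}^2\ge-\frac23\|\kappa\|^2$. This proves (17).

**Step 5: conclusion.** Adding (15) and (17),
$$16(\Theta+\Lambda)\ge\tfrac13\sum_{i,k}\|K_{ik}\|^2+8E\|g\|^2+o(\eta^2).$$
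By (14), $K_{ik}$ and $G_2$ are $o(\eta)$, and so is $\sigma\partial_0c_3+P_2$ on $V_\pm$. By (2), $\delta_i=o(\eta)$ for $i\ge1$. Hence $c_3$ and $\partial_0c_3$ are $o(\eta)$ on $V_\pm$, and so is $P_2$. Finally, (12) and (13) give $P_3=o(\eta)$. This proves (10).

### 5.4 The pole at infinity, and a better frame

By (10), $K$, $b_1$ and $G_0'$ are $o(\eta)$. By Lemma 4,
$$c_3=\kappa_3(\xi_0)x_0^3/6+o(\eta),\qquad c_4\approx\kappa_4(\xi_0)x_0^4/24 .$$
We have $\mathbb E_t\!:\!x_0^m\!:\ =(\sigma t)^m$. For a polynomial $p$ in $x'$, $\mathbb E_tp\to p(0)$ as $t\to\infty$.

Suppose $\sigma>0$. Since $\mathbb E_tU=O(\eta^2)$, its coefficients of $t^3$ and $t^2$ show that $\kappa_3(\xi_0)$ and $z$ are $o(\eta)$. The coefficient of $t^4$ in $Z$ is then $\approx\sigma^4\kappa_4(\xi_0)/24$. So $\delta_0=o(\eta)$.

Suppose $\sigma=0$. Then $\mathbb E_tU$ grows at most linearly in $t$. The coefficient of $t^2$ in $Z$ is $\approx\frac12(:\!P\!:(0))^2+\frac12\|G_0\|^2$. So $G_0=o(\eta)$.

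In both cases $\delta=o(\eta)$, and the remaining errors can be absorbed by moving the frame. Write $P_2=\frac12\langle Bx',x'\rangle$ and $G_1=\langle\gamma,x'\rangle$. By (10), $B=A\Omega-\Omega A+o(\eta)$, where:

- in case (A), $\Omega_{ij}=B_{ij}/(\lambda_i-\lambda_j)$ if $\lambda_i\ne\lambda_j$, and $\Omega_{ij}=0$ otherwise;
- in case (B), $\Omega=(AB-BA)/4$.

In both cases $\Omega$ is antisymmetric, is $O(\eta)$, and preserves weights. Define
$$\tilde\xi'=\xi'+\Omega\xi'+A^{-1}\gamma,\qquad\tilde\xi_0=\xi_0+G_0/\sigma\quad(\text{if }\sigma>0).$$
Then $\tilde\xi_i\in\mathcal H_{w_i}$ and $Q^\diamond(\tilde\xi)=F+o(\eta)$. By (3),
$$\delta(\tilde\xi_i)\le\delta+O(\delta^{1/2}\eta+\eta^2)=o(\eta).$$

The frame relations for $\tilde\xi$ hold up to $o(\eta)$. The terms linear in $\Omega$ cancel by antisymmetry. The terms linear in $\gamma$ or $G_0$ either vanish by freeness or are $O(\delta^{1/2}\eta)$ by (3).

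Lemma 3(b) now gives a frame with error $o(\eta)$. This contradicts the choice of $\xi$. ∎

## 6. Proof of Proposition 8 in case (C)

Now $P=zx^k$ and $G=\sum_{j<k}x^jG_j$, with $G_j$ in distinct chaoses. Also $\deg G'<k$. Write $\kappa_m=\kappa_m(\xi)$.

Consider a diagram for the coefficient of $x^m$ in $b$. Every component contains one of the $k$ vertices of $K$. Some component of size at least three contains two of them. By Lemma 4, the diagram is negligible unless, apart from isolated pairs, it consists of one triangle, two triangles, or one component of size four.

In each of these cases $m\le k$, and for one triangle $k+m$ is odd. Hence
$$b\approx\kappa_3\beta+b_2 .$$
Here $\beta$ is a fixed polynomial of degree less than $k$ with the parity of $k-1$, and $b_2=O(\delta^2)$ has degree at most $k$.

The even part $\rho_{\rm ev}$ of (7) is determined linearly by $T$, so $\rho_{\rm ev}\approx0$. The operator $\mathcal D$ changes the degree at infinity by $2-k$ and divides the leading coefficient by $k$. We read off Laurent coefficients at infinity from Lemma 9.

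The coefficient of $x^6$ is $\approx\kappa_3^2/72$. So $\kappa_3=o(\eta)$, and every second-order term containing $\kappa_3$ is negligible.

The coefficient of $x^4$ is then $\approx\kappa_4/24+z^2/(2k^2)$. So $\delta$ and $z$ are $o(\eta)$.

The terms of $\rho$ of first order in $\kappa_3$ are odd functions. What remains is
$$\rho_{\rm ev}\approx z\,\mathcal DH_k+\tfrac12\sum_{j<k}\|G_j\|^2\,\mathcal D^2(H_j^2).$$
Here $\mathcal D^2(H_{k-1}^2)=\mathcal DH_k/k$ has degree $2$. For $j\le k-2$, the functions $\mathcal D^2(H_j^2)$ have the distinct degrees $2j+4-2k\le0$. By linear independence, $G_j=o(\eta)$ for $j\le k-2$.

Put $\tilde\xi=\xi+G_{k-1}/k$. Then $F=\tilde\xi^{\diamond k}+o(\eta)$, $\delta(\tilde\xi)=o(\eta)$ and $\|\tilde\xi\|=1+O(\eta^2)$. After normalization, $\tilde\xi$ contradicts the choice of $\xi$. This completes the proofs of Proposition 8 and Theorem 1. ∎

## 7. Proof of Theorem 2

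**Part 1.** Vary $M$ distinct nonzero eigenvalues. The map to their power sums of orders $2,\dots,M$ has rank $M-1$, by the Vandermonde determinant. Its level set therefore contains a curve. Nearby points of the curve have the same first $M$ moments but a different spectrum, and hence a different law.

Parts 2 and 3 use the following fact.

*Let $\mathcal S\subset\mathbb R^e$ be closed under addition and have nonempty interior. Let $\mathcal C$ be the convex cone it generates. If $v\in\operatorname{int}\mathcal C$, then $nv\in\mathcal S$ for large $n$. If $\mathcal C=\mathbb R^e$, then $\mathcal S=\mathbb R^e$.*

To see this, take finitely many $v_j\in\mathcal S$. Sums of small balls show that $\mathcal S$ contains a closed ball of radius $\sum|v_j|$, centred at some point $y$. Rounding coefficients to integers gives $y+\operatorname{cone}(v_j)\subset\mathcal S$. Now choose the $v_j$ so that their cone has $v$ in its interior, or is all of $\mathbb R^e$.

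We apply this to sets of cumulant vectors. They are closed under addition, by taking independent sums. They have interior points, by the Vandermonde argument applied to $\sum\lambda_iH_2(N_i)$ or to $\sum\lambda_iH_6(N_i)$.

**Part 2.** Let $\mathcal S$ consist of the vectors $(\kappa_3,\dots,\kappa_{M+1})$ of centred Gaussian polynomials of degree at most three. If $\mathcal C$ is not the whole space, some nonzero linear functional is nonnegative on $\mathcal S$. By scaling, the highest cumulant $\kappa_m$ occurring in it has constant sign on these polynomials.

This is false. Take $f$ with $f'(x)=1+2ax-x^2$. As $\epsilon\to0$, the leading diagrams for $\kappa_m(f(\epsilon N)/\epsilon)$ are trees. There are $(m-2)!/\prod(d_i-1)!$ labelled trees with degrees $d_i$. Hence
$$\kappa_m\big(f(\epsilon N)/\epsilon\big)=\epsilon^{m-2}\,\frac{d^{m-2}}{dx^{m-2}}f'(x)^m\Big|_{x=0}+O(\epsilon^{m-1}).$$
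The leading coefficient is a positive multiple of $(d/dy)^{m-2}(1-y^2)^m$ at $y=-a/\sqrt{1+a^2}$. This nonzero polynomial has integral zero over $(-1,1)$, so it takes both signs there.

Thus $(0,\dots,0,1)\in\mathcal S$. Normalizing the variance gives the required $F$.

**Part 3.** Within $\mathcal H_2$, ten moments determine $\sum_i\lambda_i^2\prod_{j=1}^4(\lambda_i-j)^2$. If this vanishes, all eigenvalues lie in $\{1,2,3,4\}$, and the power sums determine their multiplicities.

Next we show that $\kappa_{10}$ can be negative on $\mathcal H_6$. For independent standard normal variables $X_i,X_i',W$, put
$$P_\ell=\sum_{i\le\ell}X_iX_i'+\ell^{-1/2}\,W\sum_{i\le\ell}H_2(X_i)-H_3(W).$$
In a connected diagram with ten vertices, the $X$-edges and $X'$-edges form cycles. A cycle with $j$ legs of type $W$ contributes $\ell^{1-j/2}$. If $j=0$, it is the whole diagram. If $j=1$, it has an odd number of vertices, at least three.

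The leading diagrams are therefore three triangles attached to one vertex $-H_3(W)$. So
$$\kappa_{10}(P_\ell)=-c\,\ell^{3/2}+O(\ell),\qquad c>0 .$$

Fix $\ell$ for which this is negative, and give $X_i,X_i',W$ the weights $2,4,2$. Replace each variable of weight $w$ by a normalized sum of many independent copies of $H_w(N)$, and use Wick products. By the pairing argument, $P_\ell$ is a limit in all moments of elements of $\mathcal H_6$. Likewise $\lambda H_2(N)/2$ is such a limit, with weight $3$.

Let $\mathcal S$ consist of the vectors $(\kappa_2,\dots,\kappa_{10})$ on $\mathcal H_6$, and let $v$ be the vector of $Y_1$. Suppose $v\notin\operatorname{int}\mathcal C$. Then some nonzero functional is nonnegative on $\mathcal S$ and nonpositive at $v$.

Its value at $\lambda H_2(N)/2$ is a nonzero nonnegative polynomial in $\lambda$, of degree at most ten, that vanishes at $0,1,2,3,4$. All these zeros are double, so the coefficient of $\kappa_{10}$ in the functional is positive. Scaling then gives $\kappa_{10}\ge0$ on $\mathcal H_6$, a contradiction.

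Hence $nv\in\mathcal S$ for large $n$, and $nv$ is the cumulant vector of $Y_n$. By (4), no element of $\mathcal H_6$ has the law of $Y_n$. ∎
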